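# A finitely presented group isomorphic to its direct square, and the arithmetic of direct products

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a nontrivial finitely presented group $G$ with $G\cong G\times G$. It has Kazhdan's property (T). We then determine which commutative semigroups can be represented by finitely presented groups under direct product: they are exactly the subsemigroups of recursively presented commutative semigroups. In particular, there is a finitely presented group isomorphic to its cube but not to its square.

## 1. Introduction

Can a nontrivial finitely presented group be isomorphic to its direct square? This question, usually attributed to Hirshon, is Problem FP2 in the Baumslag–Myasnikov–Shpilrain list [BMS].

The question also arises in Osin's study of the space of marked groups [O1]. His zero-one law leads to *condensed* groups, whose isomorphism classes have no isolated points. His first examples are finitely generated groups with $G\cong G\times G$. He asks for a finitely presented condensed group, and for a nonzero finitely generated ring with $R\cong R\times R$.

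The best previous results known to me are the following.

* Tyrer Jones [J1] constructed a nontrivial finitely generated group with $G\cong G\times G$, and Meier [Me] gave a simpler construction. See also Hirshon [Hi]. Tyrer Jones [J2] also obtained finitely generated groups with $G\cong G^3\not\cong G^2$.
* Baumslag and Miller [BM] constructed a nontrivial finitely presented group that *maps onto* its direct square.
* Osin [O2] constructed finitely presented condensed groups as HNN extensions.
* The recent preprint [X] constructs a finitely generated ring isomorphic to its square. Passing to elementary matrices, it obtains a finitely generated Kazhdan group isomorphic to its square.

To my knowledge the finitely presented problem has remained open. We solve it.

**Theorem A.** *There is a nonzero finitely presented ring $R$ with $R\cong R\times R$. There is a nontrivial finitely presented group $G$ with property (T) such that $G\cong G\times G$. The group can be chosen to contain every finitely presented group.*

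Let $\mathcal F$ be the commutative semigroup of isomorphism classes of finitely presented groups under direct product. Let $\mathcal K\subseteq\mathcal F$ be the subsemigroup of groups with property (T). Theorem A says that $\mathcal K$ has a nontrivial idempotent. The next theorem identifies all subsemigroups of $\mathcal F$ up to isomorphism.

**Theorem B.** *For a commutative semigroup $M$ the following are equivalent.*

1. *$M$ embeds in $\mathcal F$.*
2. *$M$ embeds in $\mathcal K$.*
3. *$M$ embeds in a recursively presented commutative semigroup.*

Here a recursive presentation has countably many generators and a recursively enumerable (r.e.) set of relations. Theorem B is a counterpart of Ketonen's theorem [K] that countable Boolean algebras represent every countable commutative semigroup. For finitely presented groups some restriction beyond countability is necessary (Remark 6.3).

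**Corollary.**

1. *Every finitely generated commutative semigroup, and every countable abelian group, embeds in $\mathcal K$.*
2. *For every $q\ge1$ there is a finitely presented Kazhdan group $G$ such that, for $m,n\geq 1$, $G^m\cong G^n$ if and only if $m\equiv n \pmod q$. For $q=2$ this gives $G\cong G^3\not\cong G^2$.*
3. *There are infinitely many pairwise non-isomorphic, elementarily equivalent, finitely presented Kazhdan groups, each a direct factor of every other.*

Theorem B rests on a transfer principle from commutative rings to groups. For a group $G$, let $\operatorname{Max}G$ be the set of maximal proper normal subgroups. Give it the coarsest topology in which every set $\{N: g\in N\}$, $g\in G$, is closed. For a commutative ring $A$, let $\operatorname{Max}A$ be the maximal spectrum with the Zariski topology.

Let $F$ be a finitely generated free group. An *effective $F$-ring* is a ring $A=P/I$, where:

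* $P=\{p_0,p_1,\dots\}$ is a bijectively numbered commutative ring with computable operations;
* $F$ acts on $P$ by computable automorphisms;
* $I$ is an $F$-invariant r.e. ideal.

**Theorem C.** *Let $A$ be an effective $F$-ring. There are finitely presented Kazhdan groups $G_e$, indexed by the idempotents $e\in A$, such that*

1. *$G_{e+f}\cong G_e\times G_f$ whenever $ef=0$;*
2. *$G_{ge}\cong G_e$ for all $g\in F$;*
3. *$\operatorname{Max}G_e$ is homeomorphic to $\operatorname{Max}(Ae)$.*

Section 2 gives a short explicit proof of Theorem A, independent of the rest of the paper. Sections 3 and 4 prove Theorem C. Sections 5 and 6 prove Theorem B.

Rings are associative and unital. Finite presentations of rings and tensor products are over $\mathbb Z$. We write $[g,h]=ghg^{-1}h^{-1}$ and $\mathbb N=\{0,1,\dots\}$.

## 2. Proof of Theorem A

### Steinberg groups

For a ring $S$ and $n\ge3$, the Steinberg group $\operatorname{St}_n(S)$ has generators $x_{ij}(r)$, where $1\le i\ne j\le n$ and $r\in S$. The relations are
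$$x_{ij}(r)x_{ij}(r')=x_{ij}(r+r'),$$
$$[x_{ij}(r),x_{jk}(r')]=x_{ik}(rr')\quad(i\neq k),\qquad [x_{ij}(r),x_{kl}(r')]=1\quad(j\ne k,\ i\ne l).$$
This group is perfect. Sending $x_{ij}(r)$ to the corresponding elementary matrix defines a homomorphism $g\mapsto\bar g$ to $\operatorname{GL}_n(S)$. In particular, $\operatorname{St}_n(S)\neq1$ if $S\ne0$. We use three published results.

* **(S1)** If $S$ is finitely presented and $n\ge4$, then $\operatorname{St}_n(S)$ is finitely presented (Krstić–McCool [KM, Theorem 3]).
* **(S2)** If $S$ is finitely generated, then $\operatorname{St}_n(S)$ has property (T) (Ershov–Jaikin-Zapirain [EJ]).
* **(S3)** If $n\ge5$, every central extension of $\operatorname{St}_n(S)$ splits (Kervaire and Steinberg; see [Mi, proof of Theorem 5.10]).

We also need the following standard facts.

**Lemma 2.1.**

(a) *$\operatorname{St}_n(S\times S')\cong \operatorname{St}_n(S)\times \operatorname{St}_n(S')$.*

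(b) *If $N\trianglelefteq \operatorname{St}_n(S)$, then $J(N)=\{r:x_{ij}(r)\in N\}$ is an ideal independent of $i,j$. For any ideal $J$, the quotient of $\operatorname{St}_n(S)$ by the normal closure of the subgroups $x_{ij}(J)$ is $\operatorname{St}_n(S/J)$.*

(c) *Fix $k$. For a column $r$ with $r_k=0$ put $x_{*k}(r)=\prod_{i\neq k} x_{ik}(r_i)$, and define $x_{k*}(r)$ similarly for rows. If $g$ is a product of generators not involving the index $k$, then*
$$g\,x_{*k}(r)\,g^{-1}=x_{*k}(\bar g r),\qquad g\,x_{k*}(r)\,g^{-1}=x_{k*}(r\bar g^{-1}).$$
*If in addition $\bar g=1$, then $g$ is central.*

*Proof.* (a) Let $r\in S\times0$ and $r'\in0\times S'$. The relations show that $x_{ij}(r)$ commutes with $x_{kl}(r')$ when $(k,l)\ne(j,i)$. It therefore also commutes with $x_{ji}(r')=[x_{jm}(r'),x_{mi}((0,1))]$, where $m\ne i,j$. This gives a homomorphism from the direct product that is inverse to the natural map.

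(b) If $x_{ij}(r)\in N$ and $k\ne i,j$, then $x_{ik}(rs)$ and $x_{kj}(sr)$ lie in $N$ for all $s\in S$. Iterating gives the first claim. The second follows by comparing presentations.

(c) It suffices to check the formulas when $g$ is a generator, and then they follow directly from the relations. The elements $x_{*k}(r)$ and $x_{k*}(r)$ generate the group, which gives the last claim. ∎

### The example

Put $D=\mathbb Z[1/2]$. Let $\Gamma$ be the group of $9\times9$ matrices over $D$ of the block form
$$\begin{pmatrix} I_2&*&*&*\\0&B&*&*\\0&0&B'&*\\0&0&0&1\end{pmatrix},\qquad B,B'\in\operatorname{SL}_3(D).$$
Cornulier, using a criterion of Abels, proved that $\Gamma$ is finitely presented [C, Definition 2.4 and §3, with block sizes $2,3,3,1$ and $p=2$].

The upper right $2\times1$ block is a central subgroup $D^2\le\Gamma$. The group $\operatorname{GL}_2(D)$, placed in the upper left block, acts on $\Gamma$ by conjugation. On the central subgroup $D^2$ this is the standard action.

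Let $x,y,t\in\Gamma$ be the central elements corresponding to the vectors $(1,0)$, $(0,1)$, $(1/2,0)$. Thus $t^2=x$. Define
$$R=D[\Gamma]/(x-1,\ y+1).$$
This ring is finitely presented. It is nonzero, because it is a free $D$-module on a transversal of $\langle x,y\rangle\cong\mathbb Z^2$ in $\Gamma$.

In $R$ the element $t$ is central, $t^2=1$, and $2$ is invertible. Therefore
$$R\cong R/(t-1)\times R/(t+1)=\frac{D[\Gamma]}{(t-1,\ y+1)}\times\frac{D[\Gamma]}{(ty-1,\ y+1)}.$$
The matrices $\begin{pmatrix}1/2&0\\0&1\end{pmatrix}$ and $\begin{pmatrix}1/2&0\\1&1\end{pmatrix}$ lie in $\operatorname{GL}_2(D)$. They induce automorphisms of $\Gamma$ that fix $y$ and send $x$ to $t$ and to $ty$, respectively. Hence both factors are isomorphic to $R$, and
$$R\cong R\times R.$$
By (S1), (S2) and Lemma 2.1(a), **the group $\operatorname{St}_4(R)$ is nontrivial, is finitely presented, has property (T), and is isomorphic to its direct square.**

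For the last assertion of Theorem A, let $U$ be a finitely presented acyclic group containing every finitely presented group [BDM]. The group ring $\Lambda=R[U]$ is finitely presented and satisfies $\Lambda\cong\Lambda\times\Lambda$. So $G=\operatorname{St}_4(\Lambda)$ has all the properties above.

Let $H=\langle x_{12}(\Lambda),x_{21}(\Lambda)\rangle$. By Whitehead's lemma its matrix image contains $\operatorname{diag}([g,h],1,1,1)$ for all $g,h\in U$. Since $U$ is perfect, this image contains a copy of $U$. By Lemma 2.1(c), the preimage of that copy in $H$ is a central extension of $U$. The extension splits because $H_1(U)=H_2(U)=0$. Thus $U$ embeds in $G$. ∎

## 3. Commutative rings as centres of finitely presented rings

Let $A$ be a central subring of a ring $S$. We say that $S$ *compresses to* $A$ if, for every finite $E\subseteq S$, there are $b,c\in S$ with
$$bc=1,\qquad bEc\subseteq A.$$
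In that case $A$ is the whole centre of $S$.

**Theorem 3.1.** *Every effective $F$-ring $A$ is a central subring of a finitely presented ring $R$ such that $R$ compresses to $A$ and the action of $F$ extends to $R$.*

We store all of $A$ in a single infinite row vector $\eta$. Operators that repeat a given operator infinitely often, as in Wagoner's infinite sum rings [Wa], then allow finitely many relations to make every entry of $\eta$ central.

### Computing with finitely many relations

Let $W$ be the free abelian group on the set of sequences $\omega\in\mathbb N^{\mathbb N}$. Define operators on $W$ by
$$v(\omega)=0\omega,\qquad s(n\omega)=(n+1)\omega,$$
where juxtaposition denotes concatenation.

Let $T$ be a ring acting on $W$, with elements $s,v$ that act in this way. Put $v_n=s^nv$. For a tuple $w=(w_1,\dots,w_p)$ put $v_w=v_{w_1}\cdots v_{w_p}$, with $v_\varnothing=1$.

An element $t\in T$ *computes* a partial function $f:\mathbb N^p\to\mathbb N^q$, where $p,q\geq 0$, if
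$$t\,v_w=v_{f(w)}\quad\text{in }T\text{, for all }w\in\mathbb N^p.$$
The right side means $0$ when $f(w)$ is undefined. Such an element acts on $W$ by $w\omega\mapsto f(w)\omega$.

Call $T$ a *system* if it is finitely presented and has a finite generating set each member of which computes some partial function. The free ring $\mathbb Z\langle s,v\rangle$ is a system. Imposing finitely many relations that hold on $W$ turns a system into a system.

The next lemma is a version of Kleene's equational description of recursive functions; compare [BT].

**Lemma 3.2.** *Let $f$ be a total computable function. By adding finitely many generators and relations, any system can be enlarged to a system in which some element computes $f$.*

*Proof.* For each row of the table, adjoin a generator that acts on $W$ by the indicated function, and impose the indicated relations. The relations hold on $W$. Induction on the first argument shows that the new generator computes the function.

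| generator | function | relations |
|---|---|---|
| $\varepsilon$ | $n\mapsto\varnothing$ | $\varepsilon v=1,\ \varepsilon s=\varepsilon$ |
| $\delta$ | $0\mapsto\varnothing$, undefined for $n>0$ | $\delta v=1,\ \delta s=0$ |
| $t'$, where $t$ computes $g$ | $(n,w)\mapsto(n,g(w))$ | $t'v=vt,\ t's=st'$ |
| $u$ | $(m,n)\mapsto(n,m)$ | $uv=v',\ us=s'u$ |
| $d$ | $n\mapsto(n,n)$ | $dv=vv,\ ds=ss'd$ |
| $j$, where $t$ computes a total $g:\mathbb N^p\to\mathbb N^p$ | $(n,w)\mapsto g^n(w)$ | $jv=1,\ js=tj$ |

Products of elements compute compositions. An element that computes $g$ also computes $g\times\mathrm{id}$. We can therefore delete, permute and repeat coordinates, and form tuples of functions. Primitive recursion is obtained by iterating a map of the form $(i,z,w)\mapsto(i+1,g(i,z,w),w)$. Thus every primitive recursive function can be computed in an enlargement.

Now fix a Turing machine for $f$. Let $\chi(y,w)$ be $0$ if it halts on input $w$ within $y$ steps, and $1$ otherwise. This function is primitive recursive. Define
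$$\sigma(0,y,w)=y,\qquad \sigma(z+1,y,w)=\sigma(\chi(y+1,w),\,y+1,\,w).$$
The recursion always terminates, because $f$ is total.

Let $t_1$ compute $(y,w)\mapsto y$, and let $t_2$ compute $(z,y,w)\mapsto(\chi(y+1,w),y+1,w)$. Adjoin a generator $\sigma$ with the relations $\sigma v=t_1$ and $\sigma s=\sigma t_2$, which hold on $W$. By induction on the length of the recursion, it computes the function $\sigma$. Finally, $f(w)$ is a primitive recursive function of $w$ and the time bound $\sigma(1,0,w)$. ∎

### Proof of Theorem 3.1

**Step 1: the auxiliary ring.** Write $A=P/I$. Let $\Theta$ consist of the free generators of $F$ and their inverses. Using the numbering of $P$, consider these total computable functions:

* addition $\alpha$ and multiplication $\mu$ of $P$, as maps $\mathbb N^2\to\mathbb N$;
* each $\theta\in\Theta$, as a permutation of $\mathbb N$;
* a map $\iota:\mathbb N\to\mathbb N$ enumerating the indices of the elements of $I$;
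* for each $\theta\in\Theta$, a map $\theta^\sharp$ with $\theta\circ\iota=\iota\circ\theta^\sharp$, found by search;
* a bijection $\pi:\mathbb N^2\to\mathbb N$ and its inverse.

Choose a system whose finite generating set $\Sigma_0$ contains $s,v,\varepsilon,\delta,u$ and elements computing these functions. We denote the elements by the same letters as the functions.

Adjoin $t'$ for every $t\in\Sigma_0$, as in the table, and let $\Sigma=\Sigma_0\cup\Sigma_0'$. For the new generators put $(t')'=\pi^{-1}t'\pi$. Now *every* $t\in\Sigma$ has a companion $t'$ that acts on $W$ by keeping the first entry and applying $t$ to the rest.

For $t\in\Sigma$ and $\theta\in\Theta$, impose the following relations, where $\hat\theta=\theta'\theta$:
$$t'v=vt,\qquad t's=st',\qquad uv=v',\qquad us=s'u; \tag{1}$$
$$\begin{gathered}\theta t'=t'\theta,\qquad \theta\theta^{-1}=1,\qquad\theta\iota=\iota\theta^\sharp,\qquad \hat\theta u=u\hat\theta,\\ \theta\mu=\mu\hat\theta,\qquad \theta\alpha=\alpha\hat\theta,\qquad \varepsilon\hat\theta=\theta\varepsilon,\qquad\varepsilon\theta=\varepsilon.\end{gathered} \tag{2}$$
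There are finitely many of them, and all hold on $W$. The result is a system $T$.

**Step 2: the ring $R$.** Let $n_1$ be the index of $1\in P$. Obtain $R$ from $T$ by adjoining one generator $\eta$ with the relations
$$\begin{gathered}\eta t'=t\eta\quad(t\in\Sigma),\qquad \eta\eta u=\eta\eta,\\ \eta\mu=\eta\eta,\qquad \eta\alpha=\eta\varepsilon+\varepsilon\eta,\qquad\eta v_{n_1}=1,\qquad\eta\iota=0.\end{gathered}\tag{3}$$
Then $R$ is finitely presented. Put $a_n=\eta v_n$. By (1) and (3), for $t\in\Sigma$,
$$a_nt=\eta t'v_n=ta_n,\qquad \eta a_n=\eta\eta uv_n=\eta\eta (s')^nv'=\eta s^nv\eta=a_n\eta .$$
So every $a_n$ is central.

Multiply the relations for $\mu$ and $\alpha$ in (3) on the right by $v_mv_n$, and the relation for $\iota$ by $v_n$. This gives
$$a_{\mu(m,n)}=a_ma_n,\qquad a_{\alpha(m,n)}=a_m+a_n,\qquad a_{\iota(n)}=0.$$
Also $a_{n_1}=1$. Hence $p_n\mapsto a_n$ induces a homomorphism from $A$ to the centre of $R$.

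To see that it is injective, let $T$ act on the free $A$-module $A\otimes W$. Let $\eta$ act $A$-linearly by $n\omega\mapsto (p_n+I)\cdot\omega$. All the relations (3) hold, and $a_n$ acts as the scalar $p_n+I$. We may therefore identify $A$ with its image.

**Step 3: the action of $F$.** For $\theta\in\Theta$, fix $T$ and substitute $\eta\theta$ for $\eta$. Note that $(\eta\theta)(\eta\theta)=\eta\eta\hat\theta$. By (2) and (3),
$$\eta\theta t'=t\eta\theta,\qquad \eta\eta\hat\theta u=\eta\eta\hat\theta,\qquad\eta\theta\mu=\eta\eta\hat\theta,\qquad \eta\theta\iota=\eta\iota\theta^\sharp=0,$$
$$\eta\theta\alpha=\eta\varepsilon\hat\theta+\varepsilon\eta\theta'\theta=\eta\theta\varepsilon+\varepsilon\theta\eta\theta=\eta\theta\varepsilon+\varepsilon\eta\theta .$$
Moreover $\eta\theta v_{n_1}=\eta v_{n_1}=1$. So the substitution preserves (3) and defines an endomorphism of $R$.

The endomorphisms for $\theta$ and $\theta^{-1}$ are mutually inverse, and the one for $\theta$ sends $a_n$ to $a_{\theta(n)}$. Since $F$ is free, we obtain an action on $R$ extending the action on $A$.

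**Step 4: compression.** Let $V$ be the $A$-span of all the $v_w$. Then $Vv\subseteq V$. Consider the elements $z\in R$ such that, for each $x\in V$, we have $zxv^m\in V$ for all large $m$. They form a subring. This subring contains $\Sigma$, since each member of $\Sigma$ computes a partial function. It contains $\eta$, since $\eta v_n\in A$. So it is all of $R$.

Given a finite $E\subseteq R$, choose $m$ such that
$$zv^m=\sum_w a_{z,w}v_w\qquad(z\in E,\ a_{z,w}\in A).$$
Choose $N\ge m$ at least as large as the length of every $w$ that occurs. Put
$$b=(\varepsilon-\delta)\delta^N,\qquad c=v^Nv_1.$$
Then $bc=1$ and $bzc=\sum_w a_{z,w}\,bv_{\tilde w}$, where $\tilde w=w\,0^{N-m}\,1$. There are three cases.

* If $|w|<m$, the last entry $1$ of $\tilde w$ is in position at most $N$. Hence $\delta^Nv_{\tilde w}=0$.
* If $|w|>m$, the entry of $\tilde w$ in position $N+1$ is $0$. Hence $bv_{\tilde w}=0$, because $(\varepsilon-\delta)v_0=0$.
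* If $|w|=m$, then $\tilde w$ has length $N+1$, and $bv_{\tilde w}\in\{0,1\}$.

Thus $bzc\in A$. ∎

Let $L$ be the Leavitt ring
$$L=\mathbb Z\langle l_0,l_1,l_0^*,l_1^*\mid l_0^*l_0=l_1^*l_1=1,\ \ l_0^*l_1=l_1^*l_0=0,\ \ l_0l_0^*+l_1l_1^*=1\rangle.$$
For a binary word $w=w_1\dots w_k$ put $l_w=l_{w_1}\cdots l_{w_k}$ and $l_w^*=l_{w_k}^*\cdots l_{w_1}^*$. The elements $l_wl_{w'}^*$ span $L$.

**Corollary 3.3.** *Theorem 3.1 also holds with $S=R\otimes L$ in place of $R$.*

*Proof.* The ring $S$ is finitely presented, and $F$ acts through the first factor. The ring $L$ acts on the free abelian group on $\{0,1\}^{\mathbb N}$, with $l_i$ prepending $i$. Tensoring this module with $A\otimes W$ shows that $A$ embeds in $S$.

For $z\in L$ and large $m$, the element $zl_0^m$ is an integer combination of elements $l_w$. The three cases of Step 4, with $b=l_1^*(l_0^*)^N$ and $c=l_0^Nl_1$, show that $L$ compresses to $\mathbb Z$. Hence $R\otimes L$ compresses to $A$. ∎

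## 4. Normal subgroups and the proof of Theorem C

Call a ring *of Leavitt type* if it is a quotient of $B\otimes L$ for some ring $B$. This class is closed under quotients.

**Proposition 4.1.** *Let $S$ be of Leavitt type. If $N\trianglelefteq\operatorname{St}_6(S)$ and $J(N)=0$, then $N$ is central.*

The proof adapts the double commutator argument for groups of homeomorphisms. Step 2 is a case of root elimination in the sense of Voronetsky [V]. For related results on the Leavitt algebra over $\mathbb F_2$, see [Y].

*Proof.* **Step 1: partitions.** Let $\mathcal C=\{0,1\}^{\mathbb N}$. Write $|U|$ for the uniform probability measure of a clopen set $U$.

If $U$ is the disjoint union of cylinders $[w_1],\dots,[w_k]$, put $p_U=\sum l_{w_i}l_{w_i}^*\in S$. This does not depend on the decomposition, and $p_Up_W=p_{U\cap W}$. If $U\neq\varnothing$, choose a partition of $\mathcal C$ into $k$ cylinders $[w_i']$ and put
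$$l_U=\sum l_{w_i}l_{w_i'}^*,\qquad l_U^*=\sum l_{w_i'}l_{w_i}^*.$$
Then $l_U^*l_U=1$ and $l_Ul_U^*=p_U$.

Let $\mathcal P=\{U_1,\dots,U_n\}$ be a partition of $\mathcal C$ into $n\geq6$ nonempty clopen sets. Define $\operatorname{St}(\mathcal P)$ by the Steinberg relations on generators $x_{UW}(r)$, where $U\ne W$ are parts and $r\in p_USp_W$. The map
$$x_{ij}(r)\mapsto x_{U_iU_j}(l_{U_i}rl_{U_j}^*)$$
is an isomorphism $\operatorname{St}_n(S)\to\operatorname{St}(\mathcal P)$. Under the corresponding isomorphism $M_n(S)\cong S$, the matrix $\bar g$ becomes a unit of $S$, and $\overline{x_{UW}(r)}=1+r$.

If $U,W$ are disjoint unions of parts and $r\in p_USp_W$, put
$$x(r)=\prod x_{U'W'}(p_{U'}rp_{W'}),$$
the product being over the parts $U'\subseteq U$ and $W'\subseteq W$. The factors commute. As with block matrices, these elements satisfy the Steinberg relations. So whenever $\mathcal Q$ refines $\mathcal P$, there is a homomorphism $\operatorname{St}(\mathcal P)\to\operatorname{St}(\mathcal Q)$ given by $x_{UW}(r)\mapsto x(r)$. These homomorphisms are compatible with composition and with $g\mapsto\bar g$.

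**Step 2: refinement is an isomorphism.** It suffices to split one part $U=U_1\sqcup U_2$. Fix another part $Y$ of $\mathcal P$.

Every generator of $\operatorname{St}(\mathcal Q)$ other than those of the form $x_{U_iU_j}(r)$ lifts to the generator of $\operatorname{St}(\mathcal P)$ with the same argument. The generator $x_{U_iU_j}(r)$ lifts to
$$[x_{UY}(rl_Y^*),\,x_{YU}(l_Yp_{U_j})].$$
So the refinement map is onto.

Substitute these lifts into a defining relator of $\operatorname{St}(\mathcal Q)$. The resulting word involves at most five parts of $\mathcal P$ and has trivial image in $S^\times$. By Lemma 2.1(c) it is central. The lifts therefore define a homomorphism from $\operatorname{St}(\mathcal Q)$ to the quotient of $\operatorname{St}(\mathcal P)$ by its centre. Its composite with refinement is the quotient map, so refinement has central kernel.

By (S3) this central extension splits. Since $\operatorname{St}(\mathcal P)$ is perfect, the kernel is trivial.

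Fix a six-part partition $\mathcal P_0$, and identify all these groups with $G=\operatorname{St}(\mathcal P_0)=\operatorname{St}_6(S)$. For a clopen set $Y$, let $G[Y]$ be generated by the $x(r)$ with $r\in p_USp_W$, where $U,W$ are disjoint clopen subsets of $Y$.

Suppose that $g\in G[Y]$ and that $Z$ is a nonempty clopen set disjoint from $Y$. Lemma 2.1(c), applied in a sufficiently fine partition, gives
$$gx(r)g^{-1}=\begin{cases}x(\bar gr),& r\in(1-p_Z)Sp_Z,\\ x(r\bar g^{-1}),& r\in p_ZS(1-p_Z).\end{cases}\tag{4}$$
It also shows that such a $g$ is central if $\bar g=1$.

**Step 3: conjugation keeps supports small.** We claim that for every $g\in G$ and $\tau>0$ there is $\tau'>0$ such that
$$|U|<\tau'\ \Longrightarrow\ g\,G[U]\,g^{-1}\subseteq G[Y]\ \text{ for some clopen } Y\text{ with }|Y|<\tau.\tag{5}$$
This property is preserved by products. So we may assume that $g=x(a)$ is a generator of $\operatorname{St}(\mathcal P_0)$. Then $g\in G[X]$ for some $X\ne\mathcal C$.

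The element $a$ is a finite sum of terms $b\,l_wl_{w'}^*$ with $b$ commuting with $L$. Replacing one fixed prefix by another changes measure by a bounded factor. Hence there is a constant $\kappa$ such that every clopen $U$ lies in a clopen $U'$ with
$$|U'|\le\kappa|U|,\qquad ap_U\in p_{U'}S,\qquad p_Ua\in Sp_{U'}.$$
If $|U|$ is small enough, there is a nonempty clopen $Z$, disjoint from $X\cup U'$, with $|U'\cup Z|<\tau$.

A generator $x(r)$ of $G[U]$, with $r\in p_{U_1}Sp_{U_2}$, equals $[x(rl_Z^*),x(l_Zp_{U_2})]$. By (4),
$$gx(r)g^{-1}=\big[x((1+a)rl_Z^*),\ x(l_Zp_{U_2}(1-a))\big]\in G[U'\cup Z].$$
This proves (5).

**Step 4: conclusion.** Suppose that $g\in N$ is not central. Since $G$ is perfect, its quotient by the centre has trivial centre (Grün's lemma).

Apply (5) with $\tau=1/2$, taking $\tau'\le1/2$. By Step 2, the subgroups $G[U]$ with $|U|<\tau'$ generate $G$. So one of them contains an element $h$ for which $k=[g,h]$ is not central. By (5), $k\in N\cap G[Y]$ for some $Y\ne\mathcal C$. Therefore $z=\bar k-1$ is a nonzero element of $p_YSp_Y$.

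Choose a refinement $\mathcal Q$ of $\mathcal P_0$ in which $Y$ is a union of parts and two distinct parts $Z,Z'$ lie outside $Y$. By (4), the subgroup $N$ contains
$$\big[x(l_{Z'}p_Y),\,[k,x(p_Yl_Z^*)]\big]=x_{Z'Z}(l_{Z'}zl_Z^*).$$
Put $J=SzS$. By Lemma 2.1(b), $N$ contains $x(p_UJp_W)$ for all distinct parts $U,W$ of $\mathcal Q$. Taking products gives the same statement for $\mathcal P_0$. Thus $0\ne z\in J(N)$, a contradiction. ∎

**Proposition 4.2.** *If $S$ is of Leavitt type and compresses to $A$, then $\operatorname{Max}\operatorname{St}_6(S)$ is homeomorphic to $\operatorname{Max}A$.*

*Proof.* Let $G=\operatorname{St}_6(S)$. For an ideal $J$ of $S$, let $C(J)$ be the preimage in $G$ of the centre of $\operatorname{St}_6(S/J)$. Since $[x_{12}(r),x_{23}(1)]=x_{13}(r)$, we have $J(C(J))=J$.

For any $N\trianglelefteq G$, Proposition 4.1 applied to $S/J(N)$ gives $N\subseteq C(J(N))$. Consequently
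$$N\subseteq C(J)\iff J(N)\subseteq J.\tag{6}$$

For ideals $J,J'$ of $S$ and $\mathfrak a$ of $A$, we have
$$(J+J')\cap A=(J\cap A)+(J'\cap A),\qquad \mathfrak aS\cap A=\mathfrak a.\tag{7}$$
Indeed, if $a=z+z'$ with $z\in J$ and $z'\in J'$, compressing $\{z,z'\}$ gives $a=bac=bzc+bz'c$. If $a=\sum a_iz_i$ with $a_i\in\mathfrak a$, compressing the $z_i$ gives $a=\sum a_i(bz_ic)\in\mathfrak a$.

For $\mathfrak n\in\operatorname{Max}A$, let $\tilde{\mathfrak n}$ be the sum of all ideals $J$ of $S$ with $J\cap A\subseteq\mathfrak n$. By (7), $\tilde{\mathfrak n}\cap A=\mathfrak n$. Put $N_{\mathfrak n}=C(\tilde{\mathfrak n})$, a proper normal subgroup. By (6),
$$N\subseteq N_{\mathfrak n}\iff J(N)\cap A\subseteq\mathfrak n.\tag{8}$$

If $N$ is proper, then $1\notin J(N)$, so $N$ lies in some $N_{\mathfrak n}$. By (8), the subgroups $N_{\mathfrak n}$ for distinct $\mathfrak n$ are incomparable. Thus $\mathfrak n\mapsto N_{\mathfrak n}$ is a bijection onto $\operatorname{Max}G$.

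The sets $\{N'\in\operatorname{Max}G:N\subseteq N'\}$ are closed and generate the topology of $\operatorname{Max}G$. By (8) they correspond to Zariski closed sets. Every Zariski closed set occurs, since $J(C(\mathfrak aS))\cap A=\mathfrak a$. So the bijection is a homeomorphism. ∎

**Proof of Theorem C.** Take $S$ from Corollary 3.3 and put $G_e=\operatorname{St}_6(Se)$. The ring $Se\cong S/(1-e)$ is finitely presented, is of Leavitt type, and compresses to $Ae$. By (S1) and (S2), $G_e$ is a finitely presented Kazhdan group. Statement 1 follows from Lemma 2.1(a), statement 2 from the action of $F$ on $S$, and statement 3 from Proposition 4.2. ∎

## 5. A rigid family of spectra

To show that groups are not isomorphic, we construct a ring whose spectrum remembers an action of the free group $F=\langle\theta_1,\theta_2\rangle$.

Let $\Delta$ be the graph with vertex set $F\times\mathbb N$ and edges
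$$\{(g,n),(g,n+1)\},\qquad \{(g,0),(g\theta_1,2)\},\qquad \{(g,0),(g\theta_2,3)\}.$$
Call $n$ the *level* of $(g,n)$. The graph $\Delta$ is the universal cover of a ray with two extra edges. It is therefore a tree, and its degrees are at most $3$.

The neighbours of any vertex have distinct levels. Hence every level-preserving automorphism of $\Delta$ is left translation by a unique element of $F$. The group $F$ also acts on $\Xi=\{0,1\}^{F\times\mathbb N}$, by $(g\xi)(x)=\xi(g^{-1}x)$.

Introduce the following variables, $F$-equivariantly.

* Each edge has one variable, *owned* by both of its endpoints.
* Each vertex $x$ of level $n$ has *private* variables, owned only by $x$. Their number is chosen so that $x$ owns exactly $2n+5$ variables in all. Two of the private variables are named $y_x$ and $z_x$.
* Each vertex $x$ has one further variable $e_x$, which has no owner.

Let $P$ be the polynomial ring over $\mathbb F_2$ in all these variables. It is computable, and $F$ acts on it computably. Let $I_0$ be the ideal generated by the elements $e_x^2-e_x$, the elements $e_xz_x$, and all products of two owned variables with no common owner.

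Put $\Omega=\operatorname{Max}(P/I_0)$. The values of the $e_x$ define a continuous map $\Omega\to\Xi$. Write $\Omega_U$ for the preimage of $U\subseteq\Xi$, and $\Omega_\xi$ for the fibre over $\xi$.

**Lemma 5.1.** *Let $U,V\subseteq\Xi$ be closed. If $\Omega_U$ and $\Omega_V$ are homeomorphic, there is a locally constant map $g:U\to F$ such that $\xi\mapsto g(\xi)\xi$ is a bijection $U\to V$.*

*Proof.* Let $\Omega_{\xi,x}\subseteq\Omega_\xi$ be the closed set on which all owned variables vanish, except possibly those owned by $x$. If $x$ has level $n$, this is the maximal spectrum of a polynomial ring over $\mathbb F_2$ in $2n+5-\xi(x)$ variables. It is therefore irreducible, and its dimension, measured by chains of irreducible closed sets, is
$$\dim\Omega_{\xi,x}=2n+5-\xi(x).\tag{9}$$

Take any irreducible closed subset of $\Omega_\xi$, and consider the owned variables that do not vanish identically on it. By irreducibility, any two of them are both nonzero at some point, so they have a common owner. Since $\Delta$ is a tree, all of them have a common owner. The subset therefore lies in some $\Omega_{\xi,x}$.

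The variables $y_x$ show that the sets $\Omega_{\xi,x}$ are pairwise incomparable. So they are exactly the irreducible components of $\Omega_\xi$. Two distinct components meet in an affine line if their vertices are adjacent, and only in the origin otherwise.

In particular, each $\Omega_\xi$ is connected. Since $\Xi$ is totally disconnected, the fibres are the connected components of $\Omega_U$ and of $\Omega_V$.

A homeomorphism $\varphi:\Omega_U\to\Omega_V$ thus induces a bijection $h:U\to V$. For each $\xi\in U$ it also induces an automorphism $\gamma$ of $\Delta$, with $\varphi(\Omega_{\xi,x})=\Omega_{h(\xi),\gamma x}$. By (9), $\gamma$ preserves levels and $h(\xi)(\gamma x)=\xi(x)$. So $\gamma$ is translation by an element $g(\xi)\in F$, and $h(\xi)=g(\xi)\xi$.

It remains to prove that $g$ is locally constant. Let $O_x\subseteq\Omega$ be the set of points that lie in the $x$-component of their fibre and in no other component. A point belongs to $O_x$ exactly when some monomial in owned variables, whose only common owner is $x$, is nonzero there. So the sets $O_x$ are open, and they are pairwise disjoint.

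Fix a vertex $o$. Let $q(\xi)\in\Omega_\xi$ be the point at which $y_o=1$ and all other owned variables vanish. The value of a polynomial at $q(\xi)$ depends on only finitely many coordinates of $\xi$, so $q$ is continuous. Since $q(\xi)\in O_o$, we have $\varphi(q(\xi))\in O_{g(\xi)o}$. Thus $g(\xi)o$, and hence $g(\xi)$, is locally constant. ∎

## 6. Proof of Theorem B

Let $M$ be a nonempty recursively presented commutative semigroup. Enumerating words in its generators gives a list $m_0,m_1,\dots$ of all its elements, possibly with repetitions, for which
$$\mathcal T=\{(i,j,k):m_i+m_j=m_k\}$$
is r.e.

Choose computably elements $\alpha_t,\beta_t,\gamma_t\in F$, for $t\in\mathbb N^3$, that freely generate a subgroup $F_0$. Distinct elements of the form $\theta_2^n\theta_1\theta_2^{-n}$ will do. Write $e_i=e_{(1,i)}$.

Let $I$ be the ideal of $P$ generated by $I_0$ and all $F$-translates of
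$$\gamma_te_k-\alpha_te_i-\beta_te_j,\qquad(\alpha_te_i)(\beta_te_j),\qquad\text{for } t=(i,j,k)\in\mathcal T.\tag{10}$$
Then $A=P/I$ is an effective $F$-ring. Let $X\subseteq\Xi$ be the closed invariant set on which all translates of the polynomials (10) vanish. Put $U_i=\{\xi\in X:\xi(1,i)=1\}$. Then
$$\operatorname{Max}(Ae_i)=\Omega_{U_i}.\tag{11}$$

We distinguish the sets $U_i$ by an invariant measure with values in a monoid. The next two lemmas follow ideas of Dobbertin [D] and Wehrung [We]; compare Ara–Exel [AE].

**Lemma 6.1.** *Every countable commutative monoid embeds in a countable commutative monoid with the following refinement property. Whenever $a_1+\dots+a_p=b_1+\dots+b_q$ with $p,q\ge1$, there is a $p\times q$ matrix over the monoid with row sums $a_i$ and column sums $b_j$.*

*Proof.* By iterating and taking unions, it suffices to refine one such equation in an extension of a given countable monoid $N$.

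Let $Q=\mathbb N^{p\times q}$. Let $Q_0$ be the submonoid generated by the indicator matrices of the rows and of the columns. A matrix in $Q$ lies in $Q_0$ exactly when its entries have the form $r_i+c_j$ with integers $r_i,c_j$. To see this, shift the $r_i$ and $c_j$ in opposite directions so that $\min r_i=0$. Consequently, for $y\in Q_0$ and $z\in Q$,
$$y+z\in Q_0\iff z\in Q_0.$$

The numbers $r_i,c_j$ are unique up to such a shift. Since $\sum a_i=\sum b_j$, there is therefore a well-defined homomorphism $\psi:Q_0\to N$ sending the $i$th row to $a_i$ and the $j$th column to $b_j$.

Take the quotient of $N\times Q$ by the equivalence relation generated by the moves
$$(n,y+z)\leftrightarrow(n+\psi(y),z),\qquad y\in Q_0,\ z\in Q.$$
This relation is a congruence. The moves preserve the subset $N\times Q_0$, and on that subset they preserve the function $(n,y)\mapsto n+\psi(y)$. Hence $N$ embeds in the quotient. The images of the matrix units of $Q$ give the required refinement. ∎

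**Lemma 6.2.** *There are a commutative monoid containing $M$ and an $F$-invariant finitely additive measure $\nu$ on the clopen subsets of $X$, with values in that monoid, such that $\nu(U_i)=m_i$ for all $i$.*

*Proof.* Adjoin to $M$ a new identity $0$ and a new absorbing element $\infty$. Embed the result in a monoid $M'$ given by Lemma 6.1.

Consider the finite Boolean algebras with an $M'$-valued measure of total mass $\infty$. Atoms of mass $0$ are allowed. There are countably many such structures up to isomorphism, and the class is closed under subalgebras. It has amalgamation: over each atom of the common subalgebra, take all pairs of atoms of the two extensions, and assign their masses by a refinement matrix. Amalgamating over the two-element algebra gives joint embedding.

By Fraïssé's theorem [Ho, Theorem 7.1.2], there is a countable measured Boolean algebra $\mathcal B$ that contains all these structures, and in which every isomorphism between finite measured subalgebras extends to a measure-preserving automorphism.

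Choose $E_i\in\mathcal B$ of mass $m_i$ whose complement has mass $\infty$. For $t=(i,j,k)\in\mathcal T$, choose disjoint $E',E''$ of masses $m_i,m_j$ whose union has complement of mass $\infty$. By homogeneity there are automorphisms taking $E_i$ to $E'$, $E_j$ to $E''$, and $E_k$ to $E'\sqcup E''$. Let $\alpha_t,\beta_t,\gamma_t$ act by these automorphisms, respectively. For $t\notin\mathcal T$, let them act trivially. This defines a measure-preserving action of $F_0$ with
$$\gamma_tE_k=\alpha_tE_i\sqcup\beta_tE_j\qquad(t=(i,j,k)\in\mathcal T).\tag{12}$$

Let $Y_0$ be the Stone space of $\mathcal B$, and let $Y=F\times_{F_0}Y_0$ be the induced $F$-space. The subgroup $F_0$ has infinite rank and hence infinite index. So $Y$ is a disjoint union of infinitely many copies of $Y_0$.

Summing over the copies defines an $F$-invariant measure on the compact open subsets of $Y$. Extend it to their complements by giving each complement a new absorbing value, adjoined to $M'$. The extension is finitely additive, because $Y$ is not compact.

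For $y\in Y$, put $\xi_y(g,i)=1$ if and only if $y\in gE_i$. The map $y\mapsto\xi_y$ is equivariant, and by (12) it takes values in $X$. The preimage of any clopen set is compact open or has compact open complement. The preimage of $U_i$ is $E_i$. Define $\nu$ of a clopen set to be the mass of its preimage. ∎

**Proof of Theorem B.** Clearly 2 implies 1.

For $1\Rightarrow3$, observe that $\mathcal F$ is itself recursively presented. Take finite group presentations as generators. As relations, identify presentations of isomorphic groups, and identify the sum of two presentations with the standard presentation of the direct product. These relations are r.e., by Tietze's theorem.

For $3\Rightarrow2$, we may assume that $M$ is recursively presented. Apply Theorem C to the ring $A$ above, and write $G_i=G_{e_i}$. If $t=(i,j,k)\in\mathcal T$, then (10) gives
$$G_k\cong G_{\gamma_te_k}\cong G_{\alpha_te_i}\times G_{\beta_te_j}\cong G_i\times G_j.$$

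Now suppose that $G_i\cong G_j$. By Theorem C(3) and (11), the spaces $\Omega_{U_i}$ and $\Omega_{U_j}$ are homeomorphic. By Lemma 5.1 and compactness, there are a clopen partition $U_i=V_1\sqcup\dots\sqcup V_r$ and elements $g_1,\dots,g_r\in F$ with
$$U_j=g_1V_1\sqcup\dots\sqcup g_rV_r.$$
Lemma 6.2 then gives $m_i=\nu(U_i)=\nu(U_j)=m_j$.

Choose an index $i(m)$ for each $m\in M$. The map $m\mapsto G_{i(m)}$ is an injective homomorphism $M\to\mathcal K$. ∎

**Proof of the Corollary.** Finitely generated commutative semigroups are finitely presented, by Rédei's theorem. Every countable abelian group embeds in the computable group $\bigoplus_{\mathbb N}(\mathbb Q\oplus\mathbb Q/\mathbb Z)$. This proves part 1.

For part 2, embed $\mathbb Z/q\mathbb Z$ in $\mathcal K$ and take the image of $1$.

For part 3, embed $\mathbb Z$ in $\mathcal K$ by $n\mapsto H_n$. The groups $H_n$ are pairwise non-isomorphic, and $H_m\cong H_n\times H_{m-n}$. Galvin [G] proved that if $K$ is elementarily equivalent to $K\times K'\times K''$, then it is elementarily equivalent to $K\times K'$. Since $H_0\cong H_0\times H_n\times H_{-n}$, every $H_n$ is elementarily equivalent to $H_0$. ∎

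**Remark 6.3.** Not every countable commutative semigroup embeds in $\mathcal F$.

For an irrational $\tau>0$, let $M_\tau=(\mathbb Z+\mathbb Z\tau)\cap[0,\infty)$. For each $a\in M_\tau$, adjoin two further copies of $M_\tau$ glued along $a+M_\tau$, on which $M_\tau$ acts by translation. Adjoin also an absorbing element, and declare it to be the sum of any two new elements. This gives a countable commutative semigroup $\tilde M_\tau$.

Let $c_a,c_a'$ be the zeros of the two copies indexed by $a$. For $b\in M_\tau$, we have $b+c_a=b+c_a'$ exactly when $b\ge a$. So in any commutative semigroup containing $\tilde M_\tau$, the element $a$ is a summand of $b$ exactly when $a\le b$. The images of $1$ and $\tau$ therefore determine $\tau$. Since $\mathcal F$ is countable, it contains $\tilde M_\tau$ for only countably many $\tau$.
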